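\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\TT}{\mathbb{T}^3}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\mm}{\mathfrak{m}}

\begin{document}

\title[Flexibility of the Euler-Einstein system]{The Flexibility of Classical Solutions to the Euler-Einstein System and the $C^2$ Instability of the FLRW Family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Lorentzian metrics of class $C^2$ whose Einstein tensor is, at every point, that of a perfect fluid with equation of state $p=K\rho$, where $0\le K\le 1$ and $K\ne 1/3$. We prove that these classical solutions obey an $h$-principle of Nash-Kuiper type, with no symmetry or smallness assumption. As consequences, we determine exactly which smooth metrics are locally $C^1$ limits of solutions, and we show that no smooth solution has a unique classical continuation. When the cosmological constant is positive, we show that the future stability of the Friedmann-Lema\^{\i}tre-Robertson-Walker solutions fails in the $C^2$ topology for every such $K$. There are arbitrarily small perturbations with two developments, both free of shocks and both conserving particle number. One is future causally geodesically complete, and the other contains a closed trapped surface.
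\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A self-gravitating perfect fluid is described by a time-oriented Lorentzian $4$-manifold $(M,g)$, a \emph{proper energy density} $\rho>0$, and a future-directed unit \emph{four-velocity} $u$. We fix a cosmological constant $\Lambda$ and the equation of state $p=K\rho$, where $K=c_s^2$ is the square of the speed of sound. With $G^{\mu\nu}$ denoting the Einstein tensor, the Euler-Einstein system is
\begin{equation}\label{E:EE}
G^{\mu\nu}+\Lambda g^{\mu\nu}=(1+K)\rho\,u^\mu u^\nu+K\rho\,g^{\mu\nu}.
\end{equation}
Throughout the article, $0\le K\le1$ and $K\ne1/3$.

Equation \eqref{E:EE} makes pointwise sense as soon as $g$ is $C^2$ and $\rho,u$ are continuous. We call such solutions \emph{classical}. The Euler equations then hold in the sense of distributions, by the Bianchi identity. A smooth solution also satisfies
\begin{equation}\label{E:number}
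\nabla_\mu\big(\rho^{1/(1+K)}u^\mu\big)=0,
\end{equation}
which expresses the conservation of particle number or of entropy, depending on the interpretation of the fluid. We call a classical solution \emph{conservative} if \eqref{E:number} holds in the sense of distributions. A conservative solution has no shocks, and it satisfies the entropy condition with equality.

Rodnianski and Speck \cite{RS} proved that when $\Lambda>0$ and $0<K<1/3$, the Friedmann-Lema\^{\i}tre-Robertson-Walker (FLRW) solutions on $\TT$ are future stable under irrotational perturbations that are small in a high order Sobolev norm. Their theorem bears on a basic question of cosmology: can fluid motion on small scales change the large-scale geometry, or the fate, of an expanding universe? It shows that sufficiently regular perturbations cannot. We study the same question for all classical solutions, and the answer is very different. The following summary is made precise in Theorems \ref{T:h}, \ref{T:closure}, \ref{T:nonunique} and \ref{T:FLRW}.

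\begin{quote}
\textbf{Main Results.} For a metric $g$, set $T=G+\Lambda g^{-1}$ and $\rho=\tr_gT/(3K-1)$.
\begin{enumerate}
\item (\emph{$h$-principle.}) On any $4$-manifold, every smooth metric for which $\rho>0$ and $T-K\rho g^{-1}$ is positive definite is a limit of classical solutions in the fine $C^1$ topology. The solutions can be taken conservative if the metric carries a compatible conserved current.
\item (\emph{Backreaction.}) A smooth metric is locally a $C^1$ limit of classical solutions if and only if $\rho\ge0$ and $T-K\rho g^{-1}$ is positive semidefinite.
\item (\emph{Non-uniqueness.}) Every smooth solution has a second classical continuation across every compact spacelike hypersurface.
\item (\emph{Instability of FLRW.}) Let $\Lambda>0$. Arbitrarily $C^2$-close to any expanding FLRW solution on $\TT$, there is a conservative solution on a short time interval that has two conservative continuations. The first is future causally geodesically complete. The second forms a closed trapped surface in arbitrarily short time.
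\end{enumerate}
\end{quote}

\begin{remark}
Statement (4) covers the whole range of \cite{RS}, as well as dust and all sound speeds beyond radiation. It is consistent with \cite{RS}, whose norm controls the first derivatives of the fluid variables. The continuations in (3) are not conservative. Those in (4) are, so the entropy condition does not restore uniqueness.
\end{remark}

\begin{remark}
We do not treat $K=1/3$. In that case \eqref{E:EE} fixes the scalar curvature, so the relaxed problem is not an open condition. We obtain no H\"older exponent for $\partial^2g$. We also do not settle the behavior of \emph{smooth} perturbations when $K>1/3$, a question raised in \cite{RS}.
\end{remark}

\subsection{Comparison with previous work}

The theorem of \cite{RS} builds on the work of Ringstr\"om \cite{Ri}. It was extended to fluids with vorticity by Speck \cite{Sp}, to dust by Had\v zi\'c and Speck \cite{HS}, and to radiation by L\"ubbe and Valiente Kroon \cite{LV}; see also \cite{Ol1}. For $K>1/3$, Rendall \cite{Re} predicted an instability at future infinity, which is studied in \cite{Ol2,Ma}, and certain tilted solutions are stable \cite{FMO}. These works concern solutions that are regular enough to be unique. Weak solutions of the Euler-Einstein system have been constructed under symmetry assumptions; see \cite{LR,LL} and the references there.

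Our method is convex integration, which goes back to Nash \cite{Na}, Kuiper \cite{Ku} and Gromov \cite{Gr}. De Lellis and Sz\'ekelyhidi brought it to fluid mechanics. They constructed bounded \cite{DS1} and then continuous \cite{DS3} wild solutions of the incompressible Euler equations. The subsequent $h$-principle of Daneri and Sz\'ekelyhidi \cite{DaS} is the model for ours, and the sharp H\"older exponent for that system is due to Isett \cite{Is}.

For the non-relativistic compressible equations, non-uniqueness of bounded entropy solutions was shown in \cite{DS2,Ch}, and that of continuous entropy solutions by Giri and Kwon \cite{GK}; see also \cite{Mar,MQ}. These are the closest earlier results. From this literature we take the notion of a subsolution, the use of plane waves at nearly constant density, and the idea of approaching the constraint through a sequence of open sets \cite{Gr,MS}. We know of no earlier result of this type for a fluid coupled to Einstein's equations.

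Statement (2) is an analogue for matter of Burnett's problem \cite{Bu}, which concerns high-frequency limits of vacuum spacetimes; see \cite{HL,To}. Green and Wald \cite{GW} allowed matter and showed that oscillations of $\partial g$ add a trace-free term to the averaged energy-momentum tensor. In our setting $\partial g$ converges strongly, and we determine which averaged tensors a perfect fluid can produce.

Finally, the focusing mechanism in (4) is that of an incoming null shell. Our ansatz for it is modeled on the short pulse of Christodoulou \cite{Chr}.

\subsection{Comments on the analysis}

We never solve an evolution equation, and we impose no gauge. Instead we use the metric as a potential for the energy-momentum tensor. Suppose that a stress oscillates rapidly in a non-null direction $\xi$ and is annihilated by $\xi$. Then it is, up to a small error, the change in the Einstein tensor caused by a perturbation of $g$ that is small in $C^1$. The second derivatives of the perturbation are comparable to the stress.

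At fixed density, both sides of \eqref{E:EE} and the current in \eqref{E:number} are affine in $(u,u\otimes u)$. Any two four-velocities are annihilated by a common covector, which is necessarily spacelike. Thus one can oscillate between any two velocities while respecting all five conservation laws.

A subsolution describes a mixture of velocities at each point. Our main step merges the velocities in the mixture, one at a time, into a single oscillating field. The merging is complete at \emph{every} point, and this is why the limit is continuous. To leave room for errors, we replace each velocity by an isotropic average over a tiny ball around it. This average is again affine in $(u,u\otimes u)$, so it does not interfere with the oscillations.

For (4), we start from a homogeneous subsolution in which a small part of the energy is stored in velocity fluctuations. The set of mixtures is open, and it is invariant under the addition of null dust. Hence some of the stored energy can be placed on a thin incoming light cone. As the cone converges, a trapped sphere forms.

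\subsection{Outline of the structure of the paper}

\begin{itemize}
\item Section \ref{S:notation} fixes notation.
\item Section \ref{S:sub} defines subsolutions and records the convex geometry that we need.
\item Section \ref{S:background} constructs homogeneous subsolutions near the FLRW family.
\item Section \ref{S:waves} treats a single high-frequency perturbation.
\item Section \ref{S:stage} contains the main step of the iteration.
\item Section \ref{S:h} proves the $h$-principle.
\item Section \ref{S:closure} proves the results on backreaction and non-uniqueness.
\item Section \ref{S:FLRW} proves the instability of the FLRW family.
\end{itemize}

\section{Notation}\label{S:notation}

\subsection{Tensors}
Greek indices run from $0$ to $3$, and smooth means $C^\infty$. All metrics are Lorentzian and time-oriented. A symmetric contravariant two-tensor is positive (semi)definite if it is so as a quadratic form on covectors. The divergence $\partial_\mu J^\mu$ of a vector density $J$ does not depend on any metric. We write $|g|=|\det g_{\mu\nu}|$ under square roots, and $\TT=(\mathbb R/2\pi\mathbb Z)^3$.

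\subsection{Norms}
Given a smooth metric $g_0$ and a smooth future-directed unit field $u_0$, we put $\tau=-g_0(u_0,\cdot)$. Pointwise norms $|\cdot|$ refer to the Riemannian metric $g_0+2\tau\otimes\tau$, densities being first divided by $\sqrt{|g_0|}$. We denote the Levi-Civita connection of $g_0$ by $D$, and we set $|h|_1=|h|+|Dh|$.

\subsection{Velocities}
We label timelike directions at $x$ by points of the affine space $\mathbb A_x=\{v\in T_xM:\tau(v)=1\}$, on which $g_0(v,v)=-1+|v-u_0|^2$. The open ball in $\mathbb A_x$ with center $v$ and radius $s$ is $B(v,s)$. If $v$ is timelike for the metric $g$ under discussion, then $\hat v=v/\sqrt{-g(v,v)}$. We identify a subset of $\mathbb A_x$ with the set of unit vectors $\hat v$ determined by its timelike elements.

\subsection{Running constants}
The letter $C$ denotes an absolute constant that may change from line to line. The dependence of constants implicit in $O(\cdot)$ is stated where it matters.

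\section{Subsolutions of the Euler-Einstein System}\label{S:sub}

\subsection{States}
Let $g$ be a Lorentzian inner product on a four-dimensional space $V$, and let $\HH_g$ be the hyperboloid of future-directed unit vectors. A \emph{state} is a point of the $13$-dimensional affine space
\[
\mathcal A_g=\{(w,U)\in V\times S^2V:\ g_{\mu\nu}U^{\mu\nu}=-1\}.
\]
The \emph{pure} states are $P(u)=(u,u\otimes u)$, where $u\in\HH_g$. For an open set $B\subset\HH_g$, let $\CC_g(B)$ be the interior in $\mathcal A_g$ of the convex hull of $P(B)$.

\begin{lemma}\label{L:hull}\
\begin{enumerate}
\item[(a)] If the support of a probability measure is a compact subset of $B$ with non-empty interior, then the average of $P$ lies in $\CC_g(B)$.
\item[(b)] Each $z\in\CC_g(B)$ is interior to the convex hull of at most $26$ points of $P(B)$. In particular, the condition $z\in\CC_g(B(v,s))$ is open in $(x,g,z,v,s)$.
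\item[(c)] If $z\in\CC_g(\HH_g)$, $k$ is null and $f\ge0$, then $z+(0,f\,k\otimes k)\in\CC_g(\HH_g)$.
\item[(d)] Suppose that a compactly supported probability measure on $\HH_g$ is invariant under the rotations fixing $u$. Let $\gamma$ and $1+3\varsigma$ be the first two moments of the Lorentz factor $-g(u,\cdot)$. Then the average of $P$ is $\big(\gamma u,\ (1+4\varsigma)u\otimes u+\varsigma g^{-1}\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The average lies in the convex hull of $P(B)$. If it is not interior, then some non-constant affine function $l$ on $\mathcal A_g$ is non-negative on $P(B)$ and vanishes at the average. Hence $l\circ P$ vanishes on an open subset of $\HH_g$. A quadratic polynomial with this property is a multiple of $g(u,u)+1$. So $l=0$ on $\mathcal A_g$, a contradiction.

(b) Steinitz's theorem \cite{DGK} states that an interior point of the convex hull of a subset of $\mathbb R^d$ is interior to the convex hull of at most $2d$ of its points. Being interior to the convex hull of finitely many points is stable under perturbation.

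(c) We may take $k$ future-directed. Choose a null $k'$ with $g(k,k')=-1/2$, so that $u_s=sk+s^{-1}k'\in\HH_g$ for $s>0$. As $s\to\infty$,
\[
(1-fs^{-2})z+fs^{-2}P(u_s)\longrightarrow z+(0,f\,k\otimes k).
\]
Thus the translation maps the open convex set $\CC_g(\HH_g)$ into its closure, and hence into itself.

(d) By symmetry, the averages are $\gamma u$ and $(1+3\varsigma)u\otimes u+\varsigma(g^{-1}+u\otimes u)$.
\end{proof}

For $0\le\kappa\le1$, apply (d) to the distribution of $\exp_u(\kappa y)$, where $y$ is uniform in the unit ball of $T_u\HH_g$. The average of $P$ is $\Psi_\kappa P(u)$, where
\begin{equation}\label{E:Psi}
\Psi_\kappa(w,U)=\big(\gamma_\kappa w,\ (1+4\varsigma_\kappa)U+\varsigma_\kappa g^{-1}\big).
\end{equation}
The numbers $\gamma_\kappa\ge1$ and $\varsigma_\kappa\ge0$ depend smoothly on $\kappa$ and do not depend on $u$. The map $\Psi_\kappa$ is an affine bijection of $\mathcal A_g$, and $\Psi_0$ is the identity.

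\subsection{Subsolutions}
A \emph{pair} $(g,J)$ consists of a smooth metric and a smooth vector density. We set
\[
T[g]=G+\Lambda g^{-1},\qquad \rho[g]=\frac{\tr_gT[g]}{3K-1},\qquad Q[g,J]=(J,T[g]).
\]
Where $\rho=\rho[g]$ is positive, the \emph{state} $z=(w,U)$ of the pair is defined by
\begin{equation}\label{E:state}
J=\sqrt{|g|}\,\rho^{1/(1+K)}\,w,\qquad T[g]=(1+K)\rho\,U+K\rho\,g^{-1}.
\end{equation}
Taking the trace shows that $z\in\mathcal A_g$. If $z=P(u)$ everywhere, then \eqref{E:EE} holds and $J$ is the current in \eqref{E:number}.

\begin{definition}
A pair $(g_0,J_0)$ is a \emph{subsolution} if $\rho[g_0]>0$ and its state lies in $\CC_{g_0}(\HH_{g_0})$ at every point. It is \emph{conservative} if $\partial_\mu J_0^\mu=0$. Let $u_0$ be a smooth future-directed unit field and let $r:M\to(0,1)$ be continuous. The subsolution is \emph{confined by} $(u_0,r)$ if its state lies in $\CC_{g_0}(B(u_0,r))$ at every point.
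\end{definition}

Given a subsolution and $u_0$, Lemma \ref{L:hull}(b) shows that near any point, all constants $r$ close enough to $1$ have this property. By a partition of unity, every subsolution is confined by $(u_0,r)$ for some $r$. If a given radius works on a neighborhood of a closed set, then we may keep it on that set.

\begin{lemma}\label{L:Landau}
Let $g_0$ be a smooth metric such that $\rho[g_0]>0$ and the tensor $U$ in \eqref{E:state} is positive definite. Then the endomorphism $U^\mu{}_\nu$ has a smooth future-directed unit eigenvector $u_0$, with eigenvalue $-1-q$, where $q>0$. There is a $J_0$ for which $(g_0,J_0)$ is a subsolution confined by $\big(u_0,\sqrt{6q/(1+6q)}\big)$.
\end{lemma}

\begin{proof}
Diagonalize $g_0^{-1}$ with respect to $U$. The endomorphism has one negative and three positive eigenvalues, so the negative one is simple and $u_0$ is smooth. We have $U=(1+q)u_0\otimes u_0+W$, where $W$ is positive definite on $u_0^\perp$ and has trace $q$.

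Let $\omega$ be uniform in the unit ball of $u_0^\perp$, and put $y=(5W)^{1/2}\omega$ and $u=\sqrt{1+|y|^2}\,u_0+y$. Then the average of $u\otimes u$ is $U$, and $|y|^2\le5q$. Let $w$ be the average of $u$, define $J_0$ by \eqref{E:state}, and apply Lemma \ref{L:hull}(a).
\end{proof}

\section{Background Solutions}\label{S:background}

In this section $\Lambda>0$ and $H=\sqrt{\Lambda/3}$. Fix $\bar\rho,\mathring a>0$. The corresponding FLRW solution is
\begin{equation}\label{E:FLRW}
\widetilde g=-dt^2+\widetilde a(t)^2|dx|^2,\qquad \widetilde\rho=\bar\rho\,\widetilde a^{-3(1+K)},\qquad \widetilde u=\partial_t,
\end{equation}
where $x\in\TT$, $\dot{\widetilde a}=\widetilde a\sqrt{(\Lambda+\widetilde\rho)/3}$ and $\widetilde a(0)=\mathring a$. We now store a small part of its energy in velocity fluctuations.

\begin{lemma}\label{L:homogeneous}
Let $0<r_0<1$, and suppose that $\widetilde a$ is defined on $[-t_*,t_*]$. For small $\delta>0$ there are conservative subsolutions $(g_0,J_0)$ on $[-t_*,\infty)\times\TT$, with $g_0=-dt^2+a(t)^2|dx|^2$, such that:
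\begin{enumerate}
\item[(a)] $a\to\widetilde a$ in $C^\infty([-t_*,t_*])$ as $\delta\to0$;
\item[(b)] on $\{|t|\le t_*\}$ they are confined by $(\partial_t,r_0)$;
\item[(c)] $\dot a>0$, and $e^{-Ht}a$ has a positive limit as $t\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y_0=(1-r_0^2)^{-1/2}$ and fix $\beta$ with $(Y_0+1)^{-1}<\beta<1/2$. Define functions of $a$ by
\[
m=1+\delta a^{(3K-1)/(1-\beta)},\qquad \mu=\bar\rho\,a^{-3(1+K)}m^{1-\beta},
\]
and solve $\dot a=a\sqrt{(\Lambda+\mu)/3}$ with $a(0)=\mathring a$. We have
\[
\frac a\mu\frac{d\mu}{da}=-3(1+K)+(3K-1)\frac{m-1}m\le-3 .
\]
Statements (a) and (c) follow.

The tensor $T[g_0]$ has energy density $\mu$ and isotropic pressure
\[
-\mu-\frac a3\frac{d\mu}{da}=\frac\mu m\Big(K+\frac{m-1}3\Big).
\]
Hence $\rho[g_0]=\mu/m$. Let $J_0$ have the constant components $(\bar\rho^{1/(1+K)},0,0,0)$. The state is then $\big(\gamma\partial_t,(1+4\varsigma)\partial_t\otimes\partial_t+\varsigma g_0^{-1}\big)$, with
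\[
\gamma=m^{\beta/(1+K)},\qquad 3\varsigma=\frac{m-1}{1+K}.
\]

Suppose that $Y>1$ and
\begin{equation}\label{E:moments}
\gamma^2<1+3\varsigma<1+(Y+1)(\gamma-1).
\end{equation}
These inequalities say that $(\gamma,1+3\varsigma)$ is interior to the convex hull of the arc $\{(y,y^2):1\le y\le Y\}$. So $\gamma$ and $1+3\varsigma$ are the first two moments of a smooth probability density supported in $(1,Y)$. By Lemma \ref{L:hull}(a),(d), the state lies in $\CC_{g_0}(B(\partial_t,\sqrt{1-Y^{-2}}))$.

The first inequality in \eqref{E:moments} always holds, since $m^{2\beta/(1+K)}\le1+2\beta(m-1)/(1+K)$. The second holds at each time if $Y$ is large. Thus we have a subsolution. As $\delta\to0$, the ratio $(\gamma-1)/(3\varsigma)$ tends to $\beta$ uniformly for $|t|\le t_*$. On this interval we may therefore take $Y=Y_0$, which gives (b).
\end{proof}

\section{High-Frequency Perturbations}\label{S:waves}

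\begin{lemma}\label{L:symbol}
Let $\xi$ be a covector with $g^{-1}(\xi,\xi)\ne0$, and let $S$ be a symmetric tensor with $S^{\mu\nu}\xi_\nu=0$. Put
\[
N_{\mu\nu}[S]=-\frac2{g^{-1}(\xi,\xi)}\Big(S_{\mu\nu}-\frac12(\tr_gS)g_{\mu\nu}\Big).
\]
If $\partial_\alpha\partial_\beta g_{\mu\nu}$ is changed by $\xi_\alpha\xi_\beta N_{\mu\nu}[S]$ at a point, while $g$ and $\partial g$ are unchanged there, then $T[g]$ changes by $S$ at that point.
\end{lemma}

\begin{proof}
The Ricci tensor is affine in the second derivatives of $g$. With $\bar N=N-\frac12(\tr_gN)g$, it changes by
\[
\tfrac12\big(-g^{-1}(\xi,\xi)N_{\mu\nu}+\xi_\mu\xi^\alpha\bar N_{\alpha\nu}+\xi_\nu\xi^\alpha\bar N_{\alpha\mu}\big).
\]
Here $\bar N$ is a multiple of $S$, so the last two terms vanish. What remains is $S-\frac12(\tr_gS)g$, and trace reversal gives the claim.
\end{proof}

We write $\langle\cdot\rangle$ for the average over $\phi\in\mathbb R/2\pi\mathbb Z$.

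\begin{lemma}[Plane waves]\label{L:wave}
Let $(g,J)$ be a pair with $|g-g_0|\le1$. Let $E$ be a compact subset of a coordinate chart, and let $\xi$ be a covector with constant components such that $g^{-1}(\xi,\xi)>0$ on $E$. Let $Z(x,\phi)=(j,S)$ be smooth, periodic in $\phi$ and supported in $x\in E$, where $j$ is a vector density and $S$ is a symmetric tensor. Assume that
\[
\langle Z\rangle=0,\qquad j^\mu\xi_\mu=0,\qquad S^{\mu\nu}\xi_\nu=0 .
\]
Then for large $\lambda$ there are pairs $(g_\lambda,J_\lambda)$, equal to $(g,J)$ outside $E$, such that $\partial_\mu J_\lambda^\mu=\partial_\mu J^\mu$ and, uniformly on $E$,
\begin{gather*}
|g_\lambda-g|_1=O(\lambda^{-1}),\qquad Q[g_\lambda,J_\lambda]=Q[g,J]+Z(x,\lambda\xi\cdot x)+O(\lambda^{-1}),\\
|D^2(g_\lambda-g)|\le\frac{C|\xi|^2}{g^{-1}(\xi,\xi)}\sup_\phi|S(x,\phi)|+O(\lambda^{-1}).
\end{gather*}
\end{lemma}

\begin{proof}
Let $\partial_\phi^{-1}$ denote the primitive with mean zero. Choose a constant vector $X$ with $\xi(X)=1$, put $I=\partial_\phi^{-1}j$, and set
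\begin{align*}
g_\lambda&=g+\lambda^{-2}N[\partial_\phi^{-2}S](x,\lambda\xi\cdot x),\\
J_\lambda^\mu&=J^\mu+\lambda^{-1}\partial_\nu\big[(I^\mu X^\nu-I^\nu X^\mu)(x,\lambda\xi\cdot x)\big].
\end{align*}
The divergence is unchanged by antisymmetry. Since $j^\nu\xi_\nu=0$, we have $J_\lambda-J=j+O(\lambda^{-1})$. Also $g_\lambda-g=O(\lambda^{-1})$ in $C^1$, and
\[
\partial_\alpha\partial_\beta(g_\lambda-g)=\xi_\alpha\xi_\beta N[S]+O(\lambda^{-1}).
\]
Now apply Lemma \ref{L:symbol}.
\end{proof}

\section{The Main Step of the Iteration}\label{S:stage}

Fix a subsolution $(g_0,J_0)$ confined by $(u_0,r)$, and put
\[
\rho_0=\rho[g_0],\qquad r_*=r+\tfrac12\min(r,1-r).
\]
We call a metric \emph{admissible} if $|g-g_0|<(1-r)/100$ everywhere. Suppose that $g$ is admissible, that $b,b'\in\overline{B(u_0,r_*)}$, and that $\xi(b)=0$. Computing in a $g_0$-orthonormal frame containing $u_0$, and using $1-r_*^2\ge(1-r)/2$, we find
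\begin{equation}\label{E:uniform}
g(b,b)\le-\frac{1-r}4,\qquad g^{-1}(\xi,\xi)\ge\frac{1-r}5|\xi|^2,\qquad |\hat b\otimes\hat b-\hat b'\otimes\hat b'|\le\frac{C|b-b'|}{(1-r)^2}.
\end{equation}

\begin{proposition}\label{P:stage}
Let $(g,J)$ be a pair with $g$ admissible and $0<\rho[g]<2\rho_0$. Let $v$ be a smooth section of $\mathbb A$ and let $s>0$ be continuous. Assume that $B:=B(v,s)\subset B(u_0,r_*)$ and that the state $z$ of $(g,J)$ lies in $\CC_g(B)$ at every point.

Then for any positive continuous functions $s'$ and $\varepsilon$, there are a pair $(g',J')$ with $\rho[g']>0$ and a smooth section $v'$ of $B$ such that
\begin{gather}
\partial_\mu J'^\mu=\partial_\mu J^\mu,\qquad |g'-g|_1+|\rho[g']-\rho[g]|\le\varepsilon,\label{E:s1}\\
|D^2(g'-g)|\le C(1-r)^{-3}\rho_0\,s+\varepsilon,\label{E:s2}\\
\text{the state of $(g',J')$ lies in }\CC_{g'}(B(v',s'))\text{ at every point}.\label{E:s3}
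\end{gather}

Suppose further that two sets of data $(g_0,u_0,r,g,J,v,s,s',\varepsilon)$, on possibly different manifolds, coincide on a common open set $\mathcal O$, and that $A\subset\mathcal O$ is compact. Then the two triples $(g',J',v')$ can be chosen to coincide near $A$.
\end{proposition}

The proof occupies the rest of this section. Throughout it, $\hat b$ and $\Psi_\kappa$ refer to the given metric $g$.

\subsection{Decomposition of the state}
Fix a point $x_0$. By Lemma \ref{L:hull}(b), there are at most $26$ smooth sections $b_i$ of $B$ near $x_0$ such that $z(x_0)$ is interior to the convex hull of the points $P(\hat b_i(x_0))$. Consider the linear system for weights $\theta_i$,
\[
\Psi_\kappa^{-1}z=\kappa P(\hat v)+\sum_i\theta_iP(\hat b_i),\qquad \kappa+\sum_i\theta_i=1 .
\]
At $x=x_0$ and $\kappa=0$ it has full rank and a strictly positive solution. Using a smooth right inverse, we obtain positive solutions that are smooth in $(x,\kappa)$ for $x$ near $x_0$ and $\kappa$ small.

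Choose a locally finite smooth partition of unity subordinate to these neighborhoods, with each support compact and contained in a chart. Since $\dim M=4$, we can arrange that each point lies in at most five supports. The argument will only use that it lies in at most ten.

Next choose a smooth function $\kappa:M\to(0,1)$ that is small enough for two purposes. First, the local weights are defined on each support. Second, for every $b\in\overline B$, the closed ball of radius $\kappa$ about $\hat b$ in $\HH_g$ lies in $B(b,s')$. By Lemma \ref{L:hull}(a),
\begin{equation}\label{E:room}
\Psi_\kappa P(\hat b)\in\CC_g(B(b,s'))\qquad\text{for all }b\in\overline B .
\end{equation}

For $b\in\overline B$, let $F(b)$ be the value of $(J,T)$ that \eqref{E:state} assigns to the metric $g$, the density $\rho[g]$ and the state $\Psi_\kappa P(\hat b)$. By \eqref{E:Psi},
\begin{equation}\label{E:F}
F(b)=\big(c_1\hat b,\ c_2\,\hat b\otimes\hat b+c_3\,g^{-1}\big),\qquad 0<c_2\le C\rho_0,
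\end{equation}
where $c_1,c_2,c_3$ are smooth and depend only on $x$. Multiply the local decompositions by the partition of unity, add them, and relabel. Since the maps involved are affine,
\begin{equation}\label{E:decomp}
Q[g,J]=\kappa F(v)+\sum_{i\ge1}\theta_iF(b_i),\qquad \kappa+\sum_{i\ge1}\theta_i=1 .
\end{equation}
Here each $\theta_i\ge0$ is smooth with compact support in a chart, and $b_i$ is a smooth section of $B$ near $\supp\theta_i$. The supports form a locally finite family, and each point lies in at most $260$ of them.

\subsection{Merging two velocities}

\begin{lemma}\label{L:merge}
Let $\theta=\theta_i$ and $b=b_i$ for some $i$. Let $(g^-,J^-)$ be a pair with $g^-$ admissible, let $v^-$ be a smooth section of $B$, and let $\Theta>0$ be smooth with $\Theta+\theta\le1$.

For every constant $\epsilon>0$ there are a pair $(g^+,J^+)$ and a smooth section $v^+$ of $B$ with the following properties. They equal $(g^-,J^-)$ and $v^-$ outside $\supp\theta$, the metric $g^+$ is admissible, $\partial_\mu(J^+-J^-)^\mu=0$, and
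\begin{gather*}
|g^+-g^-|_1\le\epsilon,\qquad |D^2(g^+-g^-)|\le C(1-r)^{-3}\rho_0s+\epsilon,\\
\big|Q[g^+,J^+]-Q[g^-,J^-]-(\Theta+\theta)F(v^+)+\Theta F(v^-)+\theta F(b)\big|\le\epsilon .
\end{gather*}
\end{lemma}

\begin{proof}
Let $\delta>0$ be small. Using a fine cubical partition of unity in the chart, write $\theta=\vartheta_1+\dots+\vartheta_n$. Here the $\vartheta_l\ge0$ are smooth, and each point lies in at most $16$ of their supports.

At one point of $\supp\vartheta_l$, choose a unit covector $\xi_l$ that annihilates both $v^-$ and $b$. Extend it with constant components. If the partition is fine enough, then \eqref{E:uniform} and uniform continuity give
\begin{equation}\label{E:xi}
\tfrac12\le|\xi_l|\le2,\qquad |\xi_l(v^-)|+|\xi_l(b)|\le\delta,\qquad (g^-)^{-1}(\xi_l,\xi_l)>\frac{1-r}6|\xi_l|^2
\end{equation}
on $\supp\vartheta_l$.

Fix a smooth $\sigma_0:\mathbb R\to[0,1]$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. For $0\le q\le1$, put
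\[
\sigma(q,\phi)=\sigma_0\big(\delta^{-1}(\cos\phi-\cos\pi q)\big).
\]
Then $\sigma(0,\cdot)=0$. On $[-\pi,\pi]$, the function $\sigma(q,\cdot)$ equals the indicator of $\{|\phi|<\pi q\}$ outside a set of measure at most $C\sqrt\delta$.

Let $\Theta_l=\Theta+\vartheta_1+\dots+\vartheta_l$ and $v_0=v^-$. We construct pairs and smooth sections $v_l$ successively for $l=1,\dots,n$, so that on $\supp\theta$ each $v_l$ lies on the segment $[v^-,b]$. Given $v_{l-1}$, define
\[
V_l(x,\phi)=v_{l-1}+\sigma(\vartheta_l/\Theta_l,\phi)\,(b-v_{l-1}),\qquad Z_l=\Theta_l\big(F(V_l)-\langle F(V_l)\rangle\big).
\]
The profile $Z_l$ is smooth, has mean zero, and is supported in $\supp\vartheta_l$. On that set,
\begin{equation}\label{E:mean}
\Theta_l\langle F(V_l)\rangle=\Theta_{l-1}F(v_{l-1})+\vartheta_lF(b)+O(\sqrt\delta).
\end{equation}
The constants in $O(\sqrt\delta)$ and $O(\delta)$, here and below, depend only on pointwise bounds for $F$ and $(1-r)^{-1}$ over $\supp\theta$. In particular they do not depend on $l$, on $n$, or on the derivatives of $v_{l-1}$.

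The loop $V_l$ stays on the segment $[v^-,b]$, so $|\xi_l(V_l)|\le\delta$. The term $c_3g^{-1}$ of \eqref{E:F} cancels in $Z_l$. Therefore both components of $Z_l$ have contraction $O(\delta)$ with $\xi_l$. Let $Z_l'$ be obtained from $Z_l$ by projecting every index onto $\ker\xi_l$, orthogonally for the Riemannian norm. Then $Z_l'=Z_l+O(\delta)$. By \eqref{E:uniform} and \eqref{E:F}, the tensor component of $Z_l'$ has norm at most $C(1-r)^{-2}\rho_0s$.

Apply Lemma \ref{L:wave} to the current pair with the profile $Z_l'$ and a frequency $\lambda_l$. Set $v_l(x)=V_l(x,\lambda_l\xi_l\cdot x)$. We take $\lambda_l$ so large that the $O(\lambda_l^{-1})$ errors are less than $\delta$, that the metric stays admissible, and that the last inequality in \eqref{E:xi} persists for all indices. By \eqref{E:mean}, this step changes $Q$ by
\[
\Theta_lF(v_l)-\Theta_{l-1}F(v_{l-1})-\vartheta_lF(b)+O(\sqrt\delta)
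\]
on $\supp\vartheta_l$, and it changes nothing elsewhere. It changes the metric by at most $\delta$ in $|\cdot|_1$, and its second derivatives by at most $C(1-r)^{-3}\rho_0s+\delta$.

Now sum over $l$. The main terms telescope, and at most $16$ steps affect any point. The lemma follows with $v^+=v_n$, once $\delta$ is small.
\end{proof}

\subsection{Proof of Proposition \ref{P:stage}}
By \eqref{E:room}, the openness in Lemma \ref{L:hull}(b), and the compactness of $\overline B$ at each point, there is a positive continuous function $\varepsilon_1\le\varepsilon/2$ with the following property. Suppose that a pair satisfies
\[
|g'-g|\le\varepsilon_1,\qquad |Q[g',J']-F(b)|\le\varepsilon_1
\]
at a point, for some $b\in\overline B$. Then at that point $\rho[g']>0$, $|\rho[g']-\rho[g]|\le\varepsilon/2$, and the state lies in $\CC_{g'}(B(b,s'))$.

Start from $(g,J)$, the section $v$ and the weight $\Theta=\kappa$. Apply Lemma \ref{L:merge} for $i=1,2,\dots$ in turn, each time replacing $\Theta$ by $\Theta+\theta_i$. At step $i$, take $\epsilon\le2^{-i}\min_{\supp\theta_i}\varepsilon_1$. By local finiteness the process is eventually stationary on each compact set. It therefore produces a smooth pair $(g',J')$ and a smooth section $v'$ of $B$.

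Adding the estimates and using \eqref{E:decomp}, we get $|g'-g|_1\le\varepsilon_1$ and $|Q[g',J']-F(v')|\le\varepsilon_1$. This gives \eqref{E:s1} and \eqref{E:s3}. Since at most $260$ steps affect any point, \eqref{E:s2} holds as well.

For the last assertion, take $\chi_0\in C_c^\infty(\mathcal O)$ with values in $[0,1]$ and equal to $1$ near $A$. Choose one partition of unity $\{\psi_j\}$ on $\mathcal O$, with its local decompositions, and a partition $\{\psi_j'\}$ on each of the two manifolds. On each manifold use the partition $\{\chi_0\psi_j\}\cup\{(1-\chi_0)\psi_j'\}$, whose supports overlap at most ten at a time. Take $\kappa$ to be the same small constant near $\supp\chi_0$ in both constructions.

The finitely many terms of \eqref{E:decomp} that come from $\{\chi_0\psi_j\}$ are then the same in both. Merge these first, making identical choices and using the smaller of the two tolerances. The remaining steps change nothing near $A$. \qed

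\section{The $h$-Principle}\label{S:h}

\begin{theorem}[\textbf{$h$-principle}]\label{T:h}
Let $0\le K\le1$, $K\ne1/3$ and $\Lambda\in\mathbb R$. Let $(g_0,J_0)$ be a subsolution on a $4$-manifold $M$, confined by $(u_0,r)$, and put $\rho_0=\rho[g_0]$. For every positive continuous function $\varepsilon$ on $M$, there is a classical solution $(g,\rho,u)$ of \eqref{E:EE} on $M$ such that
\begin{gather}
|g-g_0|_1+|\rho-\rho_0|\le\varepsilon,\label{E:h1}\\
|D^2(g-g_0)|\le C(1-r)^{-3}\rho_0\,r+\varepsilon,\qquad |u/\tau(u)-u_0|\le2r,\label{E:h2}\\
\partial_\mu\big(\sqrt{|g|}\,\rho^{1/(1+K)}u^\mu\big)=\partial_\mu J_0^\mu\quad\text{in the sense of distributions}.\label{E:h3}
\end{gather}
In particular, the solution is conservative if the subsolution is.

If two sets of data $(g_0,J_0,u_0,r)$ coincide on a common open set, then the two solutions can be chosen to coincide on any given compact subset of it.
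\end{theorem}

\begin{proof}
We may assume that $\varepsilon<\min\{(1-r)/100,\rho_0/2\}$. Put
\[
v_0=u_0,\qquad s_0=r,\qquad s_k=2^{-k-1}\min(r,1-r)\quad(k\ge1),
\]
so that $\sum_{k\ge0}s_k=r_*\le3r/2$. We construct pairs $(g_k,J_k)$ and smooth sections $v_k$ such that the state of $(g_k,J_k)$ lies in $\CC_{g_k}(B(v_k,s_k))$. To pass from $k$ to $k+1$, we apply Proposition \ref{P:stage} with $s'=s_{k+1}$ and tolerance $2^{-k-1}\varepsilon$.

The hypotheses of the proposition persist. Indeed, \eqref{E:s1} keeps $g_k$ admissible and keeps $|\rho[g_k]-\rho_0|<\rho_0/2$. Moreover $|v_{k+1}-v_k|<s_k$, so that $B(v_k,s_k)\subset B(u_0,r_*)$.

By \eqref{E:s1} and \eqref{E:s2}, the $g_k$ converge in $C^2_{loc}$ to a metric $g$, and $\rho:=\rho[g]>0$. The $v_k$ converge locally uniformly to a continuous section $v$ with $|v-u_0|\le r_*$. It is timelike by \eqref{E:uniform}. Let $u=\hat v$. Summing the estimates gives \eqref{E:h1} and \eqref{E:h2}.

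The state of $(g_k,J_k)$ is a convex combination of pure states with directions in $B(v_k,s_k)$, and $s_k\to0$. Hence it converges locally uniformly to $P(u)$. Passing to the limit in \eqref{E:state}, we obtain \eqref{E:EE} at every point. We also obtain $J_k\to\sqrt{|g|}\,\rho^{1/(1+K)}u$ locally uniformly. Since $\partial_\mu J_k^\mu=\partial_\mu J_0^\mu$ for all $k$, \eqref{E:h3} follows.

For the last assertion, decrease the two functions $\varepsilon$ so that they agree near the compact set. Then apply the last assertion of Proposition \ref{P:stage} at each step.
\end{proof}

\section{Backreaction and Non-Uniqueness}\label{S:closure}

\subsection{The limits of classical solutions}
Consider the pointwise condition
\begin{equation}\label{E:cone}
\rho[g]\ge0\quad\text{and}\quad T[g]-K\rho[g]\,g^{-1}\ \text{is positive semidefinite}.
\end{equation}
We say that it holds \emph{strictly} if $\rho[g]>0$ and the tensor is positive definite.

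\begin{theorem}[\textbf{Backreaction}]\label{T:closure}
Let $g$ be a smooth metric on $M$.
\begin{enumerate}
\item[(a)] If $g$ is a $C^1_{loc}$ limit of classical solutions, then it satisfies \eqref{E:cone}.
\item[(b)] If $g$ satisfies \eqref{E:cone} strictly, then it is a limit of classical solutions on $M$ in the fine $C^1$ topology.
\item[(c)] If $g$ satisfies \eqref{E:cone}, then every point has a neighborhood on which $g$ is a $C^1$ limit of classical solutions.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Every classical solution satisfies \eqref{E:cone}. In coordinates, both expressions in \eqref{E:cone} have the form
\[
A(g)\partial^2g+A'(g,\partial g)=\partial\big(A(g)\partial g\big)+A''(g,\partial g),
\]
with $A,A',A''$ smooth. They therefore converge as distributions under $C^1_{loc}$ convergence, and their signs are preserved.

(b) Combine Lemma \ref{L:Landau} with Theorem \ref{T:h}.

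(c) Use coordinates centered at the point. Any symmetric tensor is the Einstein tensor of some algebraic curvature tensor. Hence there is a homogeneous quadratic polynomial $h_{\mu\nu}(x)$ for which $\frac d{ds}T[g+sh]$ has any prescribed value at $s=0$, $x=0$.

Prescribe the value $(1+K)U+Kg^{-1}$, where $U$ is positive definite with trace $-1$. Then the $s$-derivatives at $s=0$ of the two expressions in \eqref{E:cone} are $1$ and $(1+K)U$ at the origin. They remain uniformly positive on a small neighborhood. On that neighborhood, $g+sh$ satisfies \eqref{E:cone} strictly for all small $s>0$. Apply (b) and let $s\to0$.
\end{proof}

\begin{remark}
Suppose that $T[g]$ has energy density $\mu$ and isotropic pressure $\Pi$. Then \eqref{E:cone} says that $\mu\ge0$ and that $\Pi$ lies between $K\mu$ and $\mu/3$. For example, an FLRW universe filled with both dust and radiation is a $C^1$ limit of pure dust solutions. On the other hand, no $C^1$ limit of solutions can simulate negative pressure.
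\end{remark}

\subsection{Non-uniqueness for smooth data}

\begin{theorem}[\textbf{Non-uniqueness}]\label{T:nonunique}
Let $(g_*,\rho_*,u_*)$ be a smooth solution of \eqref{E:EE} with $\rho_*>0$. Let $\Sigma$ be a compact spacelike hypersurface without boundary, and let $t$ be the Gaussian time function near $\Sigma=\{t=0\}$. For some $t_0>0$ there is a classical solution on $\{|t|<t_0\}$ that coincides with the given one for $t\le0$ and is not conservative. In particular, it is not the given solution in other coordinates.
\end{theorem}

\begin{proof}
Write $g_*=-dt^2+\bar g$, and let $u_*$ be proportional to $\partial_t+V$, where $V$ is tangent to the slices and $\bar g(V,V)<1$. Put
\[
S=(1-3K)(\bar g^{-1}-V\otimes V),\qquad \varphi(t)=e^{-1/t},\qquad g_0=g_*+\varphi(t)N[S]\quad(t>0),
\]
where $N$ is formed with $g_*$ and $\xi=dt$. By Lemma \ref{L:symbol},
\[
T[g_0]=T[g_*]+\varphi''S+O(\varphi'),\qquad \rho[g_0]=\rho_*-\big(3-\bar g(V,V)\big)\varphi''+O(\varphi').
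\]
It follows that
\[
T[g_0]-K\rho[g_0]g_0^{-1}=(1+K)\rho_*\,u_*\otimes u_*+\varphi''\Big(S+K\big(3-\bar g(V,V)\big)g_*^{-1}\Big)+O(\varphi').
\]
On covectors that annihilate $u_*$, the forms $g_*^{-1}$ and $\bar g^{-1}-V\otimes V$ agree and are positive definite. On these covectors the coefficient of $\varphi''$ equals $(1-K\bar g(V,V))g_*^{-1}$, which is positive definite. Since $\varphi''>0$ for small $t$ and $\varphi'/\varphi''\to0$, the metric $g_0$ satisfies \eqref{E:cone} strictly on some slab $\{0<t<t_0\}$.

Lemma \ref{L:Landau} gives a subsolution $(g_0,J_0)$ on this slab, confined by $(u_0,r)$. As $t\to0$ we have $U\to u_*\otimes u_*$, and hence $u_0\to u_*$ and $r\to0$ uniformly. Confinement is an open condition. After a small compactly supported change of $J_0$, we may therefore assume that $\partial_\mu J_0^\mu\not\equiv0$.

Apply Theorem \ref{T:h} with $\varepsilon=t$. By \eqref{E:h1} and \eqref{E:h2}, as $t\to0$ the differences $g-g_*$, $\rho-\rho_*$ and $u-u_*$ tend to zero uniformly, the first together with two derivatives. So the new solution joins the given one across $\Sigma$ to form a classical solution. It is not conservative, by \eqref{E:h3}.
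\end{proof}

\section{The Instability of the FLRW Family}\label{S:FLRW}

\subsection{A subsolution with a trapped surface}
Let $(g_0,J_0)$ be one of the subsolutions of Lemma \ref{L:homogeneous}. Let $\eta=\int_0^ta^{-1}dt$ be its conformal time, and fix $\eta_*\in(0,1)$ with $2\eta_*<\eta(t_*)$.

\begin{proposition}\label{P:pulse}
There are a smooth function $f:\TT\to(\eta_*/3,2\eta_*)$ and a smooth metric $g_0'$ on $M'=\{t>-t_*,\ \eta<f(x)\}$ such that:
\begin{enumerate}
\item[(a)] $g_0'=g_0$ on $M'\cap\{\eta<\eta_*/2\}$, and $(g_0',J_0)$ is a conservative subsolution;
\item[(b)] $d\eta$ and $d(\eta-f)$ are timelike for $g_0'$, with the same time orientation;
\item[(c)] some level set of $\eta$ in $M'$ contains a sphere whose two future null expansions are negative.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The ansatz.} Put $x^\pm=\eta-\eta_*\pm|x|$, where $|x|<\pi$. Consider metrics $-\Omega^2dx^+dx^-+R^2d\omega^2$, where $d\omega^2$ is the round metric and $\Omega,R$ depend on $x^\pm$. The metric $g_0$ has this form, with $\Omega_0=a$ and $R_0=a|x|$. With $A,B$ denoting angular indices, the non-zero components of the Einstein tensor are
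\begin{equation}\label{E:G}
\begin{aligned}
G_{\pm\pm}&=-\frac2R\big(\partial_\pm^2R-2\,\partial_\pm\ln\Omega\ \partial_\pm R\big),\\
G_{+-}&=\frac2R\partial_+\partial_-R+\frac2{R^2}\partial_+R\,\partial_-R+\frac{\Omega^2}{2R^2},\\
G_{AB}&=-\frac4{\Omega^2}\Big(\partial_+\partial_-\ln\Omega+\frac{\partial_+\partial_-R}R\Big)g_{AB}.
\end{aligned}
\end{equation}

Let $R_*(x^-)$ be the value of $R_0$ on the incoming cone $\{x^+=0,\ x^-<0\}$. Fix a smooth function $\psi(x^-)$ with values in $[0,1]$, equal to $0$ for $x^-\le-\eta_*$ and to $1$ for $x^-\ge-\eta_*/2$. Fix also a smooth $\chi$ that vanishes on $(-\infty,0]$, with $\chi''$ non-decreasing and $\chi'(1/2)=1$. Then $0\le\chi'\le\chi''$ on $[0,1]$.

We use three parameters, chosen in this order: $\mm\in(0,1)$, then $x_0\in(-\eta_*/2,0)$, and then $\ell>0$. Define
\[
\alpha_1(x^-)=-\frac{\mm\,\psi}{R_*},\qquad \alpha_2(x^-)=-\int_{-\eta_*}^{x^-}\frac{\alpha_1'}{R_*}.
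\]
On the layer $\mathcal L=\{0\le x^+\le\ell,\ -\eta_*\le x^-\le x_0/2\}$, define $g_0'$ by
\[
R=R_0+\ell\,\alpha_1(x^-)\chi(x^+/\ell),\qquad \ln\Omega=\ln\Omega_0+\ell\,\alpha_2(x^-)\chi(x^+/\ell).
\]
This joins $g_0$ smoothly across $x^+=0$ and across $x^-=-\eta_*$.

\emph{The curvature.} Below, the constants in $O(\ell)$ may depend on $\mm$ and $x_0$. On $\mathcal L$ we have $g_0'=g_0+O(\ell)$. Write $\Delta G=G[g_0']-G[g_0]$, with lower indices. Using \eqref{E:G} and $\alpha_2'+\alpha_1'/R_*=0$, we find
\begin{align*}
\Delta G_{--}&=O(\ell),\qquad \Delta G_{AB}=O(\ell),\\
\Delta G_{+-}&=\frac{2(R_*\alpha_1)'}{R_*^2}\chi'+O(\ell)=-\frac{2\mm\psi'}{R_*^2}\chi'+O(\ell),\\
\Delta G_{++}&=\frac{2\mm\psi}{\ell RR_*}\chi''+L\chi'+O(\ell),
\end{align*}
where
\[
L=\frac4{R_*}\big(\alpha_1\partial_+\ln\Omega_0+\alpha_2\partial_+R_0+\alpha_1\alpha_2\chi'\big).
\]

On the part of $\mathcal L$ where $x^-\le-\eta_*/2$, both $L$ and $\mm\psi'/R_*^2$ are $O(\mm)$, with constants independent of the three parameters. On the rest of $\mathcal L$ we have $\psi=1$, and $L$ is bounded independently of $\ell$. There the first two terms of $\Delta G_{++}$ have a non-negative sum when $\ell$ is small, because $\chi'\le\chi''$. Altogether,
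\[
\Delta G=f_+\,dx^+\otimes dx^++\mathcal E,\qquad f_+\ge0,\qquad |\mathcal E|\le O(\mm)+O(\ell).
\]

The state of $(g_0,J_0)$ lies in the open set $\CC_{g_0}(\HH_{g_0})$, uniformly on the compact slab $\{0\le t\le t_*\}$. Choose $\mm$ small, and later $\ell$ small. Then the metric $g_0'$, the current $J_0$, and the tensor $T[g_0']$ \emph{without} the $f_+$ term determine a positive density and a state in $\CC_{g_0'}(\HH_{g_0'})$. The covector $dx^+$ is exactly null for $g_0'$. So restoring the $f_+$ term does not change the density, and by Lemma \ref{L:hull}(c) it keeps the state in $\CC_{g_0'}(\HH_{g_0'})$. Thus $(g_0',J_0)$ is a subsolution on $\mathcal L$. It is conservative because $J_0$ has not changed.

\emph{The trapped sphere.} On the cone $x^+=0$, as $x^-\uparrow0$, we have $R_*\to0$ and $\partial_\pm R_0\to\pm\frac12a|_{\eta=\eta_*}$. Having fixed $\mm$, choose $x_0$ so close to $0$ that
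\[
\partial_-R_0<0\quad\text{and}\quad\partial_+R_0<\mm/R_*\qquad\text{at }(x^+,x^-)=(0,x_0).
\]
On the sphere $\mathcal S=\{x^+=\ell/2,\ x^-=x_0\}$,
\[
\partial_-R=\partial_-R_0+O(\ell),\qquad \partial_+R=\partial_+R_0-\mm/R_*.
\]
For small $\ell$ both are negative. Hence so are the null expansions $2\partial_\pm R/R$.

\emph{The domain.} Let $\mathcal S$ be given by $\eta=\eta_{\mathcal S}$ and $|x|=d_{\mathcal S}$. Put
\[
f_0(x)=\max\big\{\eta_{\mathcal S}-\big||x|-d_{\mathcal S}\big|,\ \eta_*/3\big\}.
\]
This function is radial and $1$-Lipschitz, and it is constant for $|x|\ge2\eta_*$. Mollifying it, multiplying by a constant slightly less than $1$, and adding a small constant, we obtain a smooth radial $f$ with Euclidean gradient less than $1$ and
\[
f_0<f<f_0+\min\{\ell/2,\ |x_0|/2,\ \eta_*/6\}.
\]

Then $\mathcal S\subset M'$. At each point of $M'$, either $\eta<\eta_*/2$, or else $x^+<\ell$ and $x^-<x_0/2$. The set $\{x^+\ge0,\ x^-\ge-\eta_*\}$ lies in $\{\eta\ge\eta_*/2\}$, so its intersection with $M'$ lies in $\mathcal L$. Setting $g_0'=g_0$ on $M'\setminus\mathcal L$ therefore gives a smooth metric satisfying (a) and (c).

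Finally, (b) is clear where $g_0'=g_0$. On $\mathcal L$, both $d\eta$ and $d(\eta-f)$ are combinations of $dx^+$ and $dx^-$ with positive coefficients, so (b) holds there as well.
\end{proof}

\subsection{The instability theorem}

\begin{theorem}[\textbf{Instability and non-uniqueness near FLRW}]\label{T:FLRW}
Let $\Lambda>0$, $0\le K\le1$ and $K\ne1/3$. Let $(\widetilde g,\widetilde\rho,\widetilde u)$ be any of the solutions \eqref{E:FLRW}, and let $\epsilon>0$. There are $t_0>0$ and two conservative classical solutions $(g_i,\rho_i,u_i)$, $i=1,2$, defined on open sets
\[
(-t_0,t_0)\times\TT\subset M_2\subset M_1=(-t_0,\infty)\times\TT,
\]
with the following properties.
\begin{enumerate}
\item[(a)] The two solutions coincide on $(-t_0,t_0)\times\TT$, and on this set
\[
\|g_i-\widetilde g\|_{C^2}+\|\rho_i-\widetilde\rho\|_{C^0}+\|u_i-\widetilde u\|_{C^0}<\epsilon .
\]
The slice $\{t=0\}$ is a Cauchy hypersurface for both.
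\item[(b)] $(M_1,g_1)$ is future causally geodesically complete. Moreover $|g_1-g_0|_1\le e^{-t}$, where $g_0=-dt^2+a^2|dx|^2$ and $e^{-Ht}a$ has a positive limit.
\item[(c)] $M_2\subset\{t<\epsilon\}$, and $(M_2,g_2)$ contains a closed trapped surface. Every classical solution that extends it and has $\{t=0\}$ as a Cauchy hypersurface is future null geodesically incomplete.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $t_*\in(0,\epsilon)$ such that $\widetilde a$ is defined on $[-t_*,t_*]$. Take $r_0$ small, and then take $\delta$ small in Lemma \ref{L:homogeneous}. Let $(g_0,J_0)$ be the resulting subsolution on $\{t>-t_*\}$, and let $(g_0',J_0)$ be the subsolution on $M'$ given by Proposition \ref{P:pulse}.

For each of them, let $u_0$ be the unit vector in the direction of $\partial_t$, and choose a confining radius that equals $r_0$ on $\{\eta\le\eta_*/3\}$. The two sets of data then coincide on $\{\eta<\eta_*/3\}$. Choose $t_0\in(0,t_*)$ with $\eta(t_0)<\eta_*/3$. Apply Theorem \ref{T:h} to both subsolutions, with the common compact set $[-t_0,t_0]\times\TT$ and with tolerances specified below. Restrict the solutions to $\{t>-t_0\}$. They are conservative and coincide for $|t|<t_0$. The estimate in (a) follows from \eqref{E:h1}, \eqref{E:h2} and Lemma \ref{L:homogeneous}(a), provided that $r_0$, $\delta$ and the tolerances are small.

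\emph{The first solution.} Take $\varepsilon\le e^{-t-t_*}/100$. Then $dt$ is timelike for $g_1$, and every future-directed causal vector $X$ satisfies $|X|\le C\,dt(X)$. Since $\TT$ is compact, the slices $\{t=\mathrm{const}\}$ are Cauchy hypersurfaces.

For completeness we argue as in \cite{Ri,RS}. The $g_0$-Hessian of $t$ is $-a\dot a|dx|^2$, which is negative semidefinite. The $g_1$-Hessian differs from it by at most $Ce^{-t}$. Along a future-directed causal geodesic of $g_1$, with primes denoting derivatives in an affine parameter, we therefore have
\[
t''\le Ce^{-t}(t')^2 .
\]
So $\ln t'+Ce^{-t}$ is non-increasing, and $t'$ is bounded. On a bounded parameter interval, the geodesic and its velocity thus remain in a compact set, and the geodesic can be extended. This proves (b).

\emph{The second solution.} The conditions (b) and (c) of Proposition \ref{P:pulse} are open in the fine $C^1$ topology. We take $\varepsilon$ so small that they hold for $g_2$. In particular, $\mathcal S$ is trapped for $g_2$.

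Consider a past-inextendible causal curve that starts in $\{\eta>0\}$. Along it $\eta-f$ decreases. While $\eta\ge0$, it therefore stays in a compact set, on which its speed is bounded by a multiple of $|d\eta|$. Being inextendible, it must reach $\{\eta=0\}$. The same reasoning applies to future-inextendible curves that start in $\{\eta<0\}$. Hence $\{t=0\}$ is a Cauchy hypersurface.

It remains to prove the incompleteness. We use Penrose's theorem \cite{Pe} in the form of \cite{KSV}: a $C^{1,1}$ spacetime is future null geodesically incomplete if it satisfies the null energy condition, has a non-compact Cauchy hypersurface, and contains a compact achronal trapped surface.

Consider an extension as in (c). It satisfies the null energy condition by \eqref{E:EE}. The past of $\mathcal S$ in the extension, down to $\{t=0\}$, lies in $M_2$, where $\eta$ is a time function. So $\mathcal S$ is achronal. The sphere $\mathcal S$ lifts to the universal cover, which has the non-compact Cauchy hypersurface $\mathbb R^3$. The cover is therefore future null geodesically incomplete, and so is the extension.
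\end{proof}

\end{document}
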